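\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,width=15.1cm,height=22.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\title{Node polynomials and hypersurfaces with many nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\emph{2020 Mathematics Subject Classification:} 14N10, 14C05, 32A60}
\keywords{Enumerative geometry, Severi degrees, node polynomials}

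\begin{document}

\begin{abstract}
Node polynomials count the $\delta$-nodal hypersurfaces in a linear system $|L^d|$ on a smooth projective $n$-fold. They are known to do so only for $\delta$ at most linear in $d$, although the linear system has dimension of order $d^n$. We prove that they are asymptotically exact for all $\delta\le d^{n-\epsilon}$, on every variety and in every dimension. For $\delta$ up to a small multiple of $d^n$ they give the logarithm of the count to all orders in $\delta/d^n$. We also show that the universal power series which generate the node polynomials converge.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be an ample line bundle on a smooth connected complex projective variety $X$ of dimension $n\ge1$. A hypersurface in $|L^d|$ is \emph{$\delta$-nodal} if its singularities are exactly $\delta$ ordinary double points. It is \emph{regular} if these points impose independent conditions on $|L^d|$, which is automatic for plane curves. The \emph{Severi degree} $N_\delta$ is the number of regular $\delta$-nodal hypersurfaces in a general $\delta$-dimensional subsystem.

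For plane curves these numbers are determined by the recursion of Caporaso and Harris \cite{CH98}, or by counting floor diagrams. Block, Gathmann, and Markwig \cite{BGM12} treated both methods for rational curves with Psi-conditions. One of the applications of floor diagrams that motivated their work concerns \emph{node polynomials}: Fomin and Mikhalkin \cite{FM10} showed that $N_\delta$ is a polynomial in $d$ for $d\ge2\delta$, and Block \cite{Blo11} computed these polynomials for $\delta\le14$. They are valid for $\delta\le2d-2$ by Kleiman and Shende \cite{KS13}, and Block's computation shows that this bound cannot be improved in general.

G\"ottsche \cite{Got98} conjectured that on any surface $N_\delta$ equals a universal polynomial $U_\delta$ in the Chern numbers if the line bundle is sufficiently ample. This was proved by Tzeng \cite{Tze12} and by Kool, Shende, and Thomas \cite{KST11}, among others. In higher dimensions the first polynomials were computed by Vainsencher \cite{Vai03} and Kazarian \cite{Kaz03}, and Rennemo \cite{Ren17} proved that they exist for all $\delta$.

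All these results need $\delta=O(d)$, whereas a hypersurface in $|L^d|$ has room for a number of nodes of order $d^n$. For $n\ge3$ there is also no recursion to fall back on. The floor plans of Markwig, Markwig, Shaw, and Shustin \cite{MMSS22} give the leading term of $N_\delta$ for surfaces in $\PP^3$ with $\delta$ fixed, but nodes that are not tropically separated cause difficulties already for $\delta=2$ \cite{BG21}.

In this paper we show that node polynomials govern almost the whole range of $\delta$. Our main result, Theorem \ref{thm-main}, states that for every $k$ there are constants $c,C>0$ with
\[
 \Big|\log\frac{N_\delta}{U_\delta}\Big|\le C\,\delta\,\Big(\frac{\delta}{d^n}\Big)^k
 \qquad\text{for all }\delta\le c\,d^n.
\]
In particular, $N_\delta/U_\delta$ tends to $1$ faster than any power of $d$, uniformly for $\delta\le d^{n-\epsilon}$. To control $U_\delta$ in this range we prove that the universal series generating the node polynomials converge in every dimension (Theorem \ref{thm-conv}).

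The main obstacle is that many nodes can lie close together or on a subvariety of small degree, and no classification of such configurations is available. We write the count as the integral of a density on $X^\delta$ and group nearby nodes into clusters. Clusters of bounded size account for the node polynomials. To bound the rest, we perturb the equations of each node independently. The perturbed problem has exactly $U_1^\delta$ solutions, and the bounded clusters already account for this number too. So large clusters are rare in the perturbed problem, and a monotonicity argument carries this conclusion back to the original one.

The tools come from several places. Densities of this kind and their clustering are familiar from the theory of random zeros \cite{BSZ00,NS12}, where Kergin interpolation has been used to deal with colliding points \cite{AL23,GS24}. We use the cluster expansion in the form of \cite{Uel04}, and a birth and death process as in \cite{FFG01}. Our ampleness bound on abelian varieties follows the method of zero estimates \cite{Phi86,Nak96}.

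In Section \ref{sec-univ} we recall the node polynomials and prove convergence. Section \ref{sec-dens} introduces the densities and contains the estimates for them. In Section \ref{sec-clus} we sum over clusters and prove the main theorem.

\section{Universal node polynomials}\label{sec-univ}

We begin with the algebraic part of the argument. A line bundle is called \emph{$(k-1)$-very ample} if its global sections surject onto its restriction to each subscheme of length at most $k$.

\subsection{Nodal hypersurfaces and node polynomials}

In this subsection $L$ is any line bundle on $X$. We write $J^1L$ for its bundle of $1$-jets.

\begin{definition}[$\tilde N_\delta$ and $U_\delta$]\label{def-numbers}
Given $\delta+1$ sections of $L$, a \emph{solution} is a point $(\lambda,x_1,\dots,x_\delta)\in\PP^\delta\times X^\delta$ such that the linear combination with coefficients $\lambda$ has vanishing $1$-jet at each $x_i$. It is \emph{simple} if it is a reduced isolated zero of these equations. This means that all $x_i$ are nodes and that the span of the sections surjects onto $\bigoplus_iL_{x_i}$. We let $\delta!\,\tilde N_\delta$ be the number of simple solutions for general sections. Further singular points are allowed here, so $N_\delta\le\tilde N_\delta$.

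Let $Y_\delta$ be the closure in the Hilbert scheme $X^{[(n+1)\delta]}$ of the locus of disjoint unions of $\delta$ first order neighborhoods of points, and set
\[
 U_\delta:=\int_{Y_\delta}c_{n\delta}\big(L^{[(n+1)\delta]}\big),
\]
where $L^{[(n+1)\delta]}$ is the tautological bundle. Thus $U_1=\int_Xc_n(J^1L)$.
\end{definition}

\begin{proposition}[Theorem 1.1 and Sections 6, 7 of \cite{Ren17}]\label{prop-ren}
There are linear forms $a_1,a_2,\dots$ in the Chern numbers of $(X,L)$, depending only on $n$, such that
\[
 \sum_{\delta\ge0}U_\delta\,t^\delta=e^{F(t)}\qquad\text{with}\qquad F(t)=\sum_{k\ge1}a_k\,t^k .
\]
\end{proposition}

\begin{lemma}\label{lem-enum}
If $L$ is $((n+1)\delta-1)$-very ample then $U_\delta=\tilde N_\delta$ and $0\le\delta!\,U_\delta\le U_1^\delta$.
\end{lemma}

\begin{proof}
We argue as in \cite{Got98}. The tautological bundle is generated by $H^0(L)$. By Kleiman's transversality theorem, $\delta+1$ general sections become dependent at exactly $U_\delta$ points of $Y_\delta$. These are reduced, lie in the open locus of Definition \ref{def-numbers}, and the sections have rank $\delta$ there. Hence $U_\delta=\tilde N_\delta$. Moreover, simple solutions are isolated zeros of a section of the globally generated bundle $\bigoplus_i\mathrm{pr}_i^*J^1L\otimes\OO(1)$ on $\PP^\delta\times X^\delta$. Its top Chern number is $U_1^\delta$.
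\end{proof}

\subsection{Very ampleness on general abelian varieties}

The bound of Lemma \ref{lem-enum} is exponential in $\delta$ if the Chern numbers are only linear in $\delta$. The following lemma provides such examples.

\begin{lemma}\label{lem-ab}
Let $(A,M)$ be a very general polarized abelian variety of dimension $g\ge2$ and type $(1,\dots,1,\chi)$. If $\chi>2k\,(2(g+1)!)^g$ then $M$ is $(k-1)$-very ample.
\end{lemma}

\begin{proof}
By Mattuck's theorem (\cite{BL04} Theorem 17.4.1) all Hodge classes on $A$ are rational multiples of powers of $M$. For $p<g$ the integral class $M^p/p!$ is primitive. As $M^g=g!\,\chi$, each subvariety $Y$ of positive dimension satisfies
\begin{equation}\label{eq-mindeg}
 M^{\dim Y}\cdot Y\ge\chi .
\end{equation}

Let $I$ be an ideal sheaf of colength at most $k$. By Lech's inequality \cite{Lec60} its multiplicities sum to at most $g!\,k$, so $I^N$ has colength at most $2kN^g$ for large $N$. Take $D$ large and $m=2g!\,D$. Since $h^0(M^D)=D^g\chi$, there is a non-zero section $s$ of $M^D\otimes I^{(g+1)m}$.

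Let $J_p$ be the ideal generated locally by the derivatives of $s$ of order at most $p$. Then $J_p\otimes M^D$ is a quotient of the sheaf of differential operators of order at most $p$ on $M^D$, which is an iterated extension of trivial bundles. As $M^3$ is globally generated and has no higher cohomology, $J_p\otimes M^{D+3}$ is globally generated.

We claim that the last of the sets $V(J_0)\supset V(J_m)\supset\dots\supset V(J_{gm})$ is finite. Otherwise two consecutive ones, $V(J_{im})$ and $V(J_{(i+1)m})$, have a common component $Y$ of some codimension $0<p<g$. All elements of $J_{im}$ then vanish to order at least $m$ along $Y$. Intersect $p$ general sections of $J_{im}\otimes M^{D+3}$. The refined B\'ezout theorem (\cite{Ful98} Section 12.3) and \eqref{eq-mindeg} give $m^p\chi\le(D+3)^p\,g!\,\chi$. This is false for $D>3$.

So the multiplier ideal $\mathcal J=\mathcal J(J_{gm}^{\,g/m})$ has finite colength. From $J_{gm}\subset I^m$ and Skoda's theorem we get $\mathcal J\subset\mathcal J(I^g)\subset I$. As $g(D+3)<m$, Nadel vanishing gives $H^1(M\otimes\mathcal J)=0$ (see \cite{Laz04} Sections 9.4 and 9.6 for both theorems). Hence $H^0(M)$ surjects onto $M/\mathcal JM$, and thus onto $M/IM$.
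\end{proof}

\subsection{Convergence of the universal series}

\begin{theorem}[Convergence]\label{thm-conv}
For each $n$ there is a constant $C$ such that all coefficients of the linear form $a_\delta$ have absolute value at most $C^\delta$.
\end{theorem}

\begin{proof}
Take $(A,M)$ as in Lemma \ref{lem-ab} with $g=2n$ and $\chi$ large. For positive integers $b=(b_1,\dots,b_n)$ let $X$ be the intersection of general members of $|M^{b_1}|,\dots,|M^{b_n}|$, and let $L=M|_X$. Then $c_j(X)=c_j(b)L^j$, where $\sum c_j(b)z^j=\prod(1+b_iz)^{-1}$. So the vector of Chern numbers of $(X,L)$ is $\chi\,v(b)$, where the entries of $v(b)$ are $g!\,b_1\cdots b_n$ times the monomials in the $c_j(b)$ of weight at most $n$. As $c_1(b),\dots,c_n(b)$ are algebraically independent, finitely many vectors $v(b)$ form a basis. It is therefore enough to bound $a_\delta(v(b))$ for fixed $b$.

By Proposition \ref{prop-ren} the polynomial $p(z)=U_\delta(z\,v(b))$ has degree at most $\delta$, and $p'(0)=a_\delta(v(b))$. By Lemmas \ref{lem-enum} and \ref{lem-ab} there is an integer $C_0$ such that $0\le p(\chi)\le(C_0\chi)^\delta/\delta!$ for all integers $\chi\ge C_0\delta$. Hence $|p(C_0\delta+j)|\le C_1^\delta$ for $j=0,\dots,\delta$. Lagrange interpolation gives
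\[
 |p(z)|\le C_1^\delta\sum_{j=0}^\delta\frac{((C_0+2)\delta)^\delta}{j!\,(\delta-j)!}\le C^\delta\qquad\text{for }|z|\le1,
\]
and the result follows from Cauchy's inequality.
\end{proof}

\section{Densities of nodes}\label{sec-dens}

From now on $L$ is ample, and $N_\delta$, $\tilde N_\delta$, $U_\delta$, $a_k$, and $F$ refer to $(X,L^d)$. Then $U_1\sim(n+1)L^nd^n$, and $|a_k|\le C^kd^n$ by Theorem \ref{thm-conv}. In this section we express the number of solutions as an integral and study how the integrand depends on the positions of the nodes.

\begin{notation}[Metrics and constants]
Fix a Hermitian metric on $L$ with positive curvature. Distances and volumes on $X$ are measured with the curvature form of $L^d$. So $X$ is covered by $O(d^n)$ unit balls, and a ball of radius $r\ge1$ by $O(r^{2n})$ of them. We give $V=H^0(X,L^d)$ the $L^2$ inner product. Every Hermitian vector space carries its standard complex Gaussian measure, and for a polynomial $P$ on it we write $\|P\|^2=\EE|P|^2$.

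Fix an integer $K\ge2$, and call a subset of $X$ \emph{small} if it has between $1$ and $K$ points. Positive constants $c,C$ and implied constants may change from line to line. They depend only on $X$, $L$, the metric, and $K$. We always assume that $d$ is large in terms of these data.
\end{notation}

\subsection{The Kac-Rice formula}

\begin{construction}[The densities $\rho^\sigma$]
Let $0\le\sigma\le1$ and $x=(x_1,\dots,x_\delta)\in X^\delta$. For $(f,g_1,\dots,g_\delta)\in V^{1+\delta}$ put $f_i=f+\sigma g_i$. In unitary frames, let $G_0(x)$ be the covariance matrix of the values $f_i(x_i)$, and $G_1(x)$ that of the $1$-jets $j^1f_i(x_i)$. Let $W_x\subset V^{1+\delta}$ be the subspace where all these $1$-jets vanish. On $W_x$ we have the polynomial $P_x=\prod_i\det\Hess f_i(x_i)$, homogeneous of degree $n\delta$. Set
\[
 \rho^\sigma(x):=\pi^{-n\delta}\,\frac{\det G_0(x)}{\det G_1(x)}\,\|P_x\|^2
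\]
if $G_1(x)$ is invertible, and $\rho^\sigma(x):=0$ otherwise. For $\sigma>0$ this function is continuous and positive on $X^\delta$. It is symmetric, so we also regard it as a function of finite subsets of $X$, with $\rho^\sigma(\emptyset)=1$.
\end{construction}

For $\delta+1$ elements of $V^{1+\delta}$ we define solutions as in Definition \ref{def-numbers}, using the equations $j^1f_i(x_i)=0$.

\begin{lemma}\label{lem-KR}
Where $G_1$ is invertible, $\rho^\sigma$ is the expected density of simple solutions for $\delta+1$ independent Gaussian elements. It is also the Chern form $c_{n\delta}$ of $\bigoplus_i\mathrm{pr}_i^*J^1L^d$, with its metric as a quotient of $V^{1+\delta}$. Moreover, if $\Omega_r\subset X^\delta$ is the set where all mutual distances exceed $r$, then
\begin{align}
 \int_{X^\delta}\rho^\sigma&=U_1^\delta\qquad\text{for }\sigma>0,\label{eq-total}\\
 \int_{X^\delta}\rho^0&\le\delta!\,\tilde N_\delta\le\lim_{r\to0}\,\liminf_{\sigma\to0}\int_{\Omega_r}\rho^\sigma,\label{eq-fatou}\\
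 \int_{X^\delta}\rho^0&=\delta!\,U_\delta\qquad\text{for }\delta\le K.\label{eq-low}
\end{align}
\end{lemma}

\begin{proof}
We apply the Kac-Rice formula (\cite{AW09} Chapter 6) on $\PP^\delta\times X^\delta$. By unitary invariance we may work at $\lambda=(1:0:\dots:0)$ and multiply by the volume $\pi^\delta/\delta!$ of $\PP^\delta$. The $1$-jets have probability density $\pi^{-(n+1)\delta}/\det G_1$ at zero. At a solution the Jacobian matrix is block triangular. Its determinant is $P_x$ times the determinant of the values of the other $\delta$ Gaussian elements. The second factor is independent of the first and has mean square $\delta!\det G_0$. This gives $\rho^\sigma$.

The solutions correspond to the intersections of the Gauss map of the quotient bundle with a randomly rotated Schubert cycle of class $c_{n\delta}$. The average of these cycles is the invariant form in their class, which is the Chern form. Integrating it gives \eqref{eq-total}.

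The first inequality in \eqref{eq-fatou} is now clear. A simple solution for $\sigma=0$ has distinct points $x_i$ and persists for small $\sigma$, so Fatou's lemma gives the second. Finally, for $\delta\le K$ the matrix $G_1$ is invertible whenever the points are distinct, and \eqref{eq-low} follows from Lemma \ref{lem-enum}.
\end{proof}

\begin{remark}[Monotonicity]\label{rem-mono}
We will often compare covariance matrices in the order of Hermitian forms. Determinants and conditional covariances (Schur complements) are monotone and homogeneous for this order. So is $\EE|P|^2$ for a homogeneous polynomial $P$, because adding an independent Gaussian vector increases it by the mean value inequality.
\end{remark}

\subsection{Small sets of nodes}

For a small set $y$ let $E_y\subset V$ be the orthogonal complement of the sections with vanishing $2$-jets on $y$, and let $\Pi_y$ be the orthogonal projection onto $E_y$. We write $B(y,r)$ for the $r$-neighborhood of $y$.

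\begin{lemma}\label{lem-interp}
There is a constant $r_0$ with the following property. For every small set $y$ and every holomorphic section $\varphi$ of $L^d$ on $B=B(y,r_0)$ there is an element of $V$ of norm at most $C\|\varphi\|_{L^2(B)}$ with the same $2$-jets on $y$. In particular,
\begin{equation}\label{eq-toeplitz}
 \|\Pi_yf\|^2\le C\int_{B(y,r_0)}|f|^2\qquad\text{for all }f\in V.
\end{equation}
\end{lemma}

\begin{proof}
Choose nearly isometric holomorphic coordinates $z_i$ centered at the points of $y$, and a cutoff function $\kappa$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The weight
\[
 \psi=(n+2)\sum_i\kappa(|z_i|/r)\log(|z_i|^2/r^2)\le0
\]
has complex Hessian at least $-C/r^2$. For a large constant $r$ this is dominated by half the curvature of $L^d\otimes K_X^{-1}$. Put $r_0=2r$. Let $\zeta$ be a cutoff function with bounded gradient, supported in $B$ and equal to $1$ where some $|z_i|\le r/2$. Then $\psi\ge-C$ on the support of $\bar\partial\zeta$. H\"ormander's theorem gives $v$ with $\bar\partial v=\varphi\,\bar\partial\zeta$ and $\int|v|^2e^{-\psi}\le C\|\varphi\|^2_{L^2(B)}$. Finiteness of this integral forces the $2$-jets of $v$ on $y$ to vanish, so $\zeta\varphi-v$ is as required.
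\end{proof}

\begin{lemma}[Factorization]\label{lem-factor}
There are constants $R_0\ge4r_0$ and $c_0>0$ such that the following holds. Let $y_1,\dots,y_m$ be small sets at mutual distance at least $R\ge R_0$, with union $x$, and put $\varepsilon=e^{-c_0R}$. Let $\xi=\sum\xi_j$ with $\xi_j\in E_{y_j}$. Then:
\begin{enumerate}
\item[(a)] $\big|\,\|\xi\|^2-\sum\|\xi_j\|^2\big|\le\varepsilon\sum\|\xi_j\|^2$.
\item[(b)] The integral of $|\xi|^2$ outside $B(x,R/2)$ is at most $\varepsilon\|\xi\|^2$.
\item[(c)] For every $\sigma$, the covariance matrix of the $2$-jets $j^2f_i(x_i)$ lies between $1-\varepsilon$ and $1+\varepsilon$ times the direct sum of the corresponding matrices for the $y_j$.
\item[(d)] $\rho^\sigma(x)=e^{O(\varepsilon|x|)}\prod_j\rho^\sigma(y_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In our normalization the Bergman kernel of $V$ is bounded by $Ce^{-c\dist(p,q)}$, see \cite{MM15} Theorem 1. By \eqref{eq-toeplitz} and duality, $\xi_j$ is the Bergman projection of an $L^2$ section of norm at most $C\|\xi_j\|$ supported in $B(y_j,r_0)$. These supports are disjoint. By Schur's test, the part of the kernel with $\dist(p,q)\ge R/4$, taken in absolute value, defines an operator of norm at most $Ce^{-cR}$. This gives (a), and then (b). The perturbations $\sigma g_i$ add a positive semidefinite block diagonal matrix to the covariance, so (a) implies (c). Part (d) follows from (c) and Remark \ref{rem-mono}.
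\end{proof}

We may assume that $\varepsilon\le\frac12$ for $R\ge R_0$. As $\sigma\to0$, part of the mass of $\rho^\sigma$ concentrates near the diagonals. The next lemma shows that it stays locally bounded.

\begin{lemma}\label{lem-mass}
For $k\le K$, unit balls $B_1,\dots,B_k\subset X$, and all $\sigma$ we have $\int_{B_1\times\dots\times B_k}\rho^\sigma\le C$.
\end{lemma}

\begin{proof}
By Fatou's lemma we may assume $\sigma>0$. By Lemma \ref{lem-factor}(d) with $R=R_0$ we may assume that all $B_i$ lie in a coordinate ball $B$ whose radius is bounded and larger than $2r_0$. Trivialize $L^d$ on $3B$ by a holomorphic section whose norm is bounded above and below. Let $u=\log\det G_1$, computed in the resulting holomorphic frames. The curvature of a quotient of a trivial bundle has entries $\sum_\mu A_{a\mu}\wedge\bar A_{b\mu}$ with $(1,0)$-forms $A_{a\mu}$, so it is bounded in terms of its trace. By Lemma \ref{lem-KR} the measure $\rho^\sigma$ is therefore at most $C(dd^cu)^{nk}$.

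Define $v$ in the same way as $u$, with $V$ replaced by the space of polynomials of degree less than $2k$, equipped with a fixed norm. Consider a linear functional of the $1$-jets at $k$ distinct points of $2B$. Its norms on the two spaces are comparable, uniformly in the points. One inequality is Lemma \ref{lem-interp}. The other holds because Kergin interpolation \cite{AP91}, with each point taken twice, is a uniformly bounded operator from $V$ to these polynomials which preserves the $1$-jets. Hence $|u-v|\le C$ on $(2B)^k$.

Both $u$ and $v$ are smooth and plurisubharmonic. For a cutoff function $\zeta$ and a closed positive form $T$ we have
\[
 \int\zeta\,dd^cu\wedge T=\int\zeta\,dd^cv\wedge T+\int(u-v)\,dd^c\zeta\wedge T .
\]
Using this $nk$ times, we bound $\int_{B^k}(dd^cu)^{nk}$ by $C\sum_j\int_{(2B)^k}(dd^cv)^j\wedge\omega^{nk-j}$, where $\omega$ is the Fubini-Study form on $\mathbb C^{nk}$. By the Cauchy-Binet formula $e^v$ is a sum of squared absolute values of polynomials of bounded degree. So these integrals are bounded by B\'ezout's theorem.
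\end{proof}

\subsection{Adding a small set to an arbitrary configuration}

Lemma \ref{lem-factor} says nothing about configurations that contain a large group of nearby points. For these we prove a one-sided estimate on average. We need some facts about the Gaussian norm.

\begin{lemma}\label{lem-fock}
Let $S$ and $Q$ be homogeneous polynomials on a Hermitian space.
\begin{enumerate}
\item[(a)] (Bombieri's inequality) $\|SQ\|\ge\|S\|\,\|Q\|$.
\item[(b)] Let $Q=\prod_jQ_j(h_j)$, where the $h_j$ are vectors of linear forms whose joint covariance is at most the identity, and each $Q_j$ is homogeneous of degree at most $D$ and has norm $1$. Then $\|SQ\|^2\le(1+D)^{\deg S}\|S\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The monomials $w^\alpha/\sqrt{\alpha!}$ in unitary coordinates are orthonormal. The adjoint $S^*$ of multiplication by $S$ is thus a differential operator with constant coefficients, and we have the identities
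\[
 \|SQ\|^2=\sum_\alpha\frac{\|(\partial^\alpha S)^*Q\|^2}{\alpha!},\qquad
 \sum_{|\alpha|=m}\frac{\|\partial^\alpha S\|^2}{\alpha!}=\binom{\deg S}{m}\|S\|^2 .
\]
The first is the Leibniz rule (see \cite{Rez93}), and its terms with $|\alpha|=\deg S$ give (a).

For (b) it suffices to show that $\|T^*Q\|^2\le D^{\deg T}\|T\|^2$ for all homogeneous $T$. The map $h=(h_j)$ is a linear contraction, and composing a polynomial with $h$ or its adjoint does not increase norms. So we may assume that the $h_j$ are disjoint blocks of unitary coordinates. The multihomogeneous parts of $T$ are orthogonal and have orthogonal images. In multidegree $(m_j)$ the map $T\mapsto T^*Q$ is the tensor product of the maps $T_j\mapsto T_j^*Q_j$. By the second identity these have squared norm at most $\binom D{m_j}\le D^{m_j}$.
\end{proof}

\begin{proposition}[Insertion inequality]\label{prop-insert}
Let $\sigma>0$, $R\ge R_0$, and $\varepsilon=e^{-c_0R}$. Let $x$ be the disjoint union of an arbitrary finite set $z$ and of small sets $y_1,\dots,y_m$ at mutual distance at least $R$. Let $\nu$ be a positive measure on small sets with $\nu\{y:\dist(y,p)<R\}\le\alpha$ for all $p\in X$. Then
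\[
 \int_{\dist(y,x)\ge R}\Big(1-\frac{\rho^\sigma(x\cup y)}{\rho^\sigma(x)\,\rho^\sigma(y)}\Big)_+d\nu(y)\le C\alpha\,(|z|+\varepsilon|x|).
\]
\end{proposition}

\begin{proof}
Put $u=|z|+\varepsilon|x|$ and $P=P_x$. Define an operator $\Gamma\ge0$ on $W_x$ by $\langle\Gamma e,e\rangle=\|\partial_eP\|^2/\|P\|^2$. For a subspace $U\subset W_x$ with orthogonal projection $\Pi_U$, split $P$ according to the degree in the coordinates of $U$. Then $\tr(\Gamma\Pi_U)$ is the mean of this degree, weighted by the squared norms of the parts. Hence $\tr\Gamma=n|x|$, and
\begin{equation}\label{eq-occ}
 \|P|_{U^\perp}\|^2\ge\big(1-\tr(\Gamma\Pi_U)\big)\|P\|^2,\qquad
 \tr(\Gamma\Pi_U)\le\frac{\EE\big(|\Pi_Uw|^2|P(w)|^2\big)}{\|P\|^2}.
\end{equation}

\textbf{Step 1:} We show that
\begin{equation}\label{eq-step1}
 \tr(\Gamma\Pi_U)\le C(\dim U+u)\qquad\text{for all }U\subset W_x .
\end{equation}
Let $h_j$ be the vector of Hessian entries at the points of $y_j$, after a linear change that makes it standard Gaussian on $W_{y_j}$. Up to a scalar we have $P_{y_j}=Q_j(h_j)$ with $\|Q_j\|=1$ and $\deg Q_j\le nK$. If we condition on the $1$-jets at all the $y_j$, the joint covariance of the $h_j$ lies between $1-\varepsilon$ and $1+\varepsilon$ by Lemma \ref{lem-factor}(c). Conditioning also on the $1$-jets at $z$ subtracts a positive semidefinite matrix of rank at most $(n+1)|z|$. So the joint covariance $\Sigma$ on $W_x$ satisfies $\Sigma\le1+\varepsilon$ and $\tr(1-\Sigma)\le Cu$. Its diagonal blocks satisfy $\Sigma_{jj}\le1$. Thus the numbers $\tau_j=\tr(1-\Sigma_{jj})$ are non-negative and sum to at most $Cu$.

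Write $P=SQ$, where $Q$ is the product of the $Q_j(h_j)$ with $\tau_j\le\frac12$. Then $\deg S\le Cu$. By Lemma \ref{lem-fock}(a) and Remark \ref{rem-mono},
\[
 \|P\|^2\ge\|S\|^2\prod_{\tau_j\le1/2}(1-\tau_j)^{nK}\ge e^{-Cu}\|S\|^2 .
\]
We may assume $U\ne0$, and put $l=\lceil\dim U+u\rceil$. Apply Lemma \ref{lem-fock}(b) to the products of $S$ with the monomials of degree $l$ in the coordinates of $U$. The rescaling of the $h_j$ needed for this costs a factor of at most $(1+\varepsilon)^{n|x|}\le e^{nu}$. Summing over the monomials gives
\[
 \EE\big(|\Pi_Uw|^{2l}|P|^2\big)\le e^{Cl}\,\EE\big(|\Pi_Uw|^{2l}|S|^2\big)
 \le e^{Cl}(\dim U+\deg S+l)^l\,\|S\|^2\le(Cl)^l\,\|P\|^2 .
\]
Now \eqref{eq-step1} follows from \eqref{eq-occ} and Jensen's inequality.

\textbf{Step 2:} Let $E\subset V^{1+|x|}$ be the span of the vectors representing the $2$-jets at $x$. Extend $\Gamma$ by zero on $W_x^\perp$. Its range lies in $E$, since $P$ depends only on these jets. Regard $V$ as the first summand of $V^{1+|x|}$, and put
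\[
 \Theta=\Gamma+\Pi_E,\qquad\theta=\theta(y)=\tr(\Theta\,\Pi_y).
\]
We show that $\rho^\sigma(x\cup y)\ge(1-C\theta)\,\rho^\sigma(x)\rho^\sigma(y)$. We may assume $\theta\le\frac12$.

A functional of the $2$-jets at $y$ is represented by a vector $v=(\xi,\xi')$ with $\xi\in E_y$ and with $\xi'$ in the new summands $V^{|y|}$. Its projection to $E$ has squared norm at most $\theta\|v\|^2$. So after conditioning on jets at $x$, the covariance of the $2$-jets at $y$ is still at least $1-\theta$ times the original one. It follows that
\begin{align*}
 \det G_0(x\cup y)&\ge(1-\theta)^K\det G_0(x)\det G_0(y),\\
 \|P_y|_{W_{x\cup y}}\|^2&\ge(1-\theta)^{nK}\|P_y\|^2 .
\end{align*}
Fischer's inequality gives $\det G_1(x\cup y)\le\det G_1(x)\det G_1(y)$.

The orthogonal complement $U$ of $W_{x\cup y}$ in $W_x\oplus V^{|y|}$ has dimension at most $(n+1)K$. Each of its unit vectors $e$ is the projection of a vector $v$ as above with $\|v\|^2\le2$, so $\|\partial_eP\|^2/\|P\|^2=\langle\Gamma\xi,\xi\rangle\le2\theta$. The first inequality of \eqref{eq-occ}, applied on $W_x\oplus V^{|y|}$, gives $\|P|_{W_{x\cup y}}\|^2\ge(1-C\theta)\|P\|^2$. Since $P_{x\cup y}=P\,P_y$, Lemma \ref{lem-fock}(a) completes this step.

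\textbf{Step 3:} It remains to integrate $\theta(y)$. Let $T$ be the operator on $V$ for which $\langle Tf,f\rangle$ is the integral of $|f|^2$ outside $B(x,R/2)$. By \eqref{eq-toeplitz} we have
\[
 \int_{\dist(y,x)\ge R}\Pi_y\,d\nu(y)\le C\alpha\,T .
\]
The projection of $E$ to $V$ is an orthogonal sum $E'\oplus E''$ with $E'=\sum_jE_{y_j}$ and $\dim E''\le C|z|$. As a Hermitian form $T$ is at most $\varepsilon$ on $E'$ by Lemma \ref{lem-factor}(b), and at most $1$ on $E''$. Hence
\[
 \tr(\Theta T)\le2\varepsilon\tr\Theta+2\tr(\Theta\,\Pi_{E''}).
\]
The first term is at most $C\varepsilon|x|$. The second is at most $Cu$ by \eqref{eq-step1}, applied to the projection of $E''$ to $W_x$.
\end{proof}

\section{Clusters of nodes}\label{sec-clus}

We now compare both $N_\delta$ and $U_\delta$ with a third sequence, which is built from small sets only. Fix a parameter $0<t_0\le c$, and define $\varepsilon$, $R$, and $\eta$ by
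\[
 \varepsilon=e^{-c_0R}=t_0^K,\qquad\eta=d^nt_0^K .
\]
Thus $R$ is a constant times $\log(1/t_0)$. No constant below depends on $t_0$.

\subsection{The generating function of clusters}

\begin{definition}[Clusters and $\Xi(\nu)$]
Join two points of a finite subset of $X$ if their distance is less than $R$. The connected components of this graph are the \emph{components} of the set. A \emph{cluster} is a small set with one component. Two clusters are \emph{compatible} if their distance is at least $R$. For a finite complex measure $\nu$ on clusters we set
\[
 \Xi(\nu):=\sum_{m\ge0}\frac1{m!}\,\nu^{\otimes m}\{(y_1,\dots,y_m)\text{ pairwise compatible}\}.
\]
Only terms with $m\le Cd^n$ occur. If $\nu\ge0$, dividing by $\Xi(\nu)$ gives a probability measure on compatible families $\omega$ of clusters, whose expectation we denote by $\EE_\nu$.

Let $dy$ be the measure on finite subsets of $X$ that is $1/k!$ times the volume of $X^k$ on sets of size $k$. We define measures on clusters and numbers $\xi_\delta\ge0$ by
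\[
 d\nu^\sigma_t(y):=t^{|y|}\rho^\sigma(y)\,dy,\qquad\Xi(\nu_t^0)=\sum_\delta\xi_\delta\,t^\delta .
\]
\end{definition}

By Lemma \ref{lem-mass} we have, for $|t|\le1$ and $p\in X$,
\begin{equation}\label{eq-alpha}
 |\nu_t^\sigma|\{y:\dist(y,p)<R\}\le C|t|R^{2nK}.
\end{equation}

\begin{proposition}\label{prop-mayer}
For complex $t$ with $|t|\le4t_0$ we have
\[
 \log\Xi(\nu^0_t)=F(t)+O(\eta),\qquad\log\Xi(\nu_t^\sigma)=U_1t+O(\eta)\quad\text{for }\sigma>0 .
\]
\end{proposition}

\begin{proof}
We use the Koteck\'y-Preiss criterion in the following form (\cite{Uel04} Theorem 1, with $a=1$). If the clusters incompatible with any given one have $|\nu|$-measure at most $1/e$, then the cluster expansion of $\log\Xi(\nu)$ converges absolutely and is bounded by $e$ times the total mass of $|\nu|$. By \eqref{eq-alpha}, the function $\log\Xi(\nu_t^\sigma)=\sum b_kt^k$ is thus holomorphic and $O(d^n)$ for $|t|\le cR^{-2nK}$. So the terms with $k>K$ contribute $O(\eta)$ for $|t|\le4t_0$. The same holds for $F$ by Theorem \ref{thm-conv}.

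Now let $k\le K$. For a function $\rho$ of finite sets put
\[
 \rho^T(x)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\rho(B),
\]
where $\pi$ runs over the partitions of $x$. Then $\frac1{k!}\int_{X^k}\rho^T$ is the coefficient of $t^k$ in the logarithm of $\sum_j\frac{t^j}{j!}\int_{X^j}\rho$. For $\rho=\rho^\sigma$ this is the coefficient of $F(t)$ if $\sigma=0$ by \eqref{eq-low}, and that of $U_1t$ if $\sigma>0$ by \eqref{eq-total}. If $\hat\rho(x)$ denotes the product of $\rho^\sigma$ over the components of $x$, then for $\rho=\hat\rho$ it is $b_k$.

Recall that $\rho^T(x)=0$ if $\rho$ is multiplicative on the subsets of $x$ across some splitting of $x$ into two non-empty parts. Let $D$ be the largest distance between the parts of such a splitting, so that $x$ has diameter at most $kD$. If $D\ge R$ then $\hat\rho^T(x)=0$, and we apply Lemma \ref{lem-factor}(d) across this splitting. If $D<R$ we apply it to the components of each block. In both cases
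\[
 |(\rho^\sigma)^T(x)-\hat\rho^T(x)|\le Ce^{-c_0\max(D,R)}\sum_\pi\prod_{B\in\pi}\rho^\sigma(B).
\]
By Lemma \ref{lem-mass} the integral of the right hand side is at most $Cd^nR^{2nK}\varepsilon$. After multiplication by $|t|^k$ this is $O(\eta)$.
\end{proof}

\subsection{Lower and upper bounds}

\begin{proposition}\label{prop-lower}
We have $\tilde N_\delta\ge e^{-C\eta}\xi_\delta$ for all $\delta$, and $N_\delta\ge e^{-C\eta}\xi_\delta$ for $\delta\le cd^n$.
\end{proposition}

\begin{proof}
Restrict the integral of $\rho^0$ in \eqref{eq-fatou} to the sets whose components are all small. These have at most $Cd^n$ points, so Lemma \ref{lem-factor}(d) gives the first claim.

For the second we show that the solutions counted by $\rho^0$ have no further singular points. The pairs $(x,f)$ with $G_1(x)$ invertible for $\sigma=0$ and with $f\in V$ singular on $x$ form an irreducible variety of dimension $\dim V-\delta$. A general $\PP^\delta$ misses the image of any proper closed subcone. Being $\delta$-nodal is an open condition on this variety, so it suffices to find one $\delta$-nodal pair.

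As $\delta\le cd^n$, we can choose $x$ with mutual distances at least $3R_0$. For each $p\notin x$ the set $x\cup\{p\}$ splits into sets of at most two points at mutual distance at least $R_0$. By Lemmas \ref{lem-interp} and \ref{lem-factor}(a), $V$ surjects onto the $2$-jets on $x\cup\{p\}$. So a general $f$ singular on $x$ has nodes there. It is smooth elsewhere, since a singularity at $p$ imposes $n+1$ further conditions.
\end{proof}

For the upper bound we need to know that increasing the measure $\nu$ does not substantially decrease the expectation of an almost increasing function. For a function $r$ of compatible families we write $D_yr(\omega)=r(\omega\cup\{y\})-r(\omega)$ if $y$ is compatible with $\omega$, and $D_yr(\omega)=0$ otherwise.

\begin{lemma}\label{lem-mono}
Let $\nu_0,\nu_1$ be finite positive measures on clusters with $\nu_0\le\frac12\nu_1$. Assume that the clusters incompatible with any given one have $\nu_1$-measure at most $\frac14$. If a bounded function $r\ge0$ satisfies $\int(-D_yr)_+\,d\nu_1(y)\le\beta r$, then $\EE_{\nu_0}r\le e^{2\beta}\,\EE_{\nu_1}r$.
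\end{lemma}

\begin{proof}
For $0<s\le1$ put $\nu_s=\nu_0+s(\nu_1-\nu_0)$ and write $\nu_1-\nu_0=\phi\,\nu_s$, where $\frac12\le\phi\le\frac1s$. The derivative of $\EE_{\nu_s}r$ is the covariance of $r$ with $\Phi(\omega)=\sum_{y\in\omega}\phi(y)$.

Consider the Markov process in which each cluster dies at rate $1$, while new clusters are proposed at rate $\nu_s$ and accepted if they are compatible with those present. It is reversible for our probability measure. It is uniformly ergodic, since it reaches the empty family in unit time with probability bounded below. If $(T_v)$ is its semigroup and $g=\int_0^\infty(T_v\Phi-\EE_{\nu_s}\Phi)\,dv$, reversibility gives
\[
 \frac{d}{ds}\,\EE_{\nu_s}r=\EE_{\nu_s}\int D_yr\,D_yg\;d\nu_s(y).
\]

To estimate $D_yg(\omega)$ for compatible $y$, run the process from $\omega\cup\{y\}$ and from $\omega$ with the same proposals and lifetimes. Call a cluster a \emph{discrepancy} if it is present in only one of the two copies. The discrepancy $y$ contributes $\phi(y)$. Every other one is born from a proposal incompatible with a living discrepancy. Such proposals have total rate at most $\frac14$ for each discrepancy, also when weighted with $\phi$, and lifetimes have mean $1$. Summing over generations gives $|D_yg-\phi(y)|\le\sum_{j\ge1}4^{-j}=\frac13$. Hence $0\le D_yg\le2\phi(y)$. As $\phi\,\nu_s\le\nu_1$, we obtain $\frac d{ds}\EE_{\nu_s}r\ge-2\beta\,\EE_{\nu_s}r$.
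\end{proof}

\begin{proposition}\label{prop-upper}
For $0<t\le2t_0$ we have $\sum_\delta\tilde N_\delta\,t^\delta\le e^{C\eta}\sum_\delta\xi_\delta\,t^\delta$.
\end{proposition}

\begin{proof}
Let $\sigma>0$ and $b>0$. Put $\nu_1=\nu^\sigma_{2t}$, and let $\nu_0$ be the restriction of $\nu_t^\sigma$ to the clusters whose points have mutual distances greater than $b$. By \eqref{eq-alpha} these measures satisfy the assumptions of Lemma \ref{lem-mono}, and Proposition \ref{prop-insert} applies to $\nu_1$ with $\alpha=Ct_0R^{2nK}$. This number is as small as we like for small $t_0$.

Every finite subset of $X$ splits uniquely into the family $\omega$ of its small components and a possibly empty set $z$ without small components. For each such $z$ define
\[
 r_z(\omega)=\rho^\sigma\Big(z\cup\bigcup_{y\in\omega}y\Big)\Big/\prod_{y\in\omega}\rho^\sigma(y)
\]
if all $y\in\omega$ have distance at least $R$ from $z$, and $r_z(\omega)=0$ otherwise. This function is bounded since $\sigma>0$. Integrating over all $z$ without small components and using \eqref{eq-total}, we get
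\begin{align}
 e^{2tU_1}&=\Xi(\nu_1)\int(2t)^{|z|}\,\EE_{\nu_1}r_z\;dz,\label{eq-u1}\\
 \sum_\delta\frac{t^\delta}{\delta!}\int_{\Omega_b}\rho^\sigma&\le\Xi(\nu_0)\int t^{|z|}\,\EE_{\nu_0}r_z\;dz.\label{eq-u0}
\end{align}

The clusters at distance less than $R$ from $z$ have $\nu_1$-measure at most $\alpha|z|$. For the other clusters compatible with $\omega$ we use Proposition \ref{prop-insert}, in which $|x|\le|z|+Cd^n$. So $r_z$ satisfies the hypothesis of Lemma \ref{lem-mono} with $\beta=C\alpha(|z|+\eta)$. For small $\alpha$ this gives
\[
 \EE_{\nu_0}r_z\le2^{|z|}e^{\eta}\,\EE_{\nu_1}r_z .
\]
By \eqref{eq-u1} the right hand side of \eqref{eq-u0} is therefore at most $\Xi(\nu_0)\,e^{\eta+2tU_1}/\Xi(\nu_1)$. By Proposition \ref{prop-mayer} this is at most $e^{C\eta}\,\Xi(\nu_0)$.

Finally let $\sigma\to0$. On small sets with mutual distances at least $b$ the density $\rho^\sigma$ converges uniformly to $\rho^0$, so the limit of $\Xi(\nu_0)$ is at most $\Xi(\nu^0_t)$. Now let $b\to0$ and apply \eqref{eq-fatou}.
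\end{proof}

\subsection{The asymptotic equality of $N_\delta$ and $U_\delta$}

To pass from generating functions to their coefficients we use the saddle point method.

\begin{lemma}\label{lem-saddle}
Let $\delta\ge1$ and $t_0=\delta/U_1$. Let $H$ be holomorphic for $|t|\le4t_0$ and real on the real axis, with $|H(t)-U_1t|\le\theta\delta$. If $\theta$ is smaller than an absolute constant, then the coefficient of $t^\delta$ in $e^H$ is
\[
 (1+O(\theta))\,\frac{\delta^\delta e^{-\delta}}{\delta!}\,\min_{t_0/2\le t\le2t_0}e^{H(t)}t^{-\delta}.
\]
\end{lemma}

\begin{proof}
By Cauchy's inequalities the minimum is attained at a critical point $t=(1+O(\theta))t_0$. For $|\varphi|\le\pi$ we have
\[
 H(te^{i\varphi})-H(t)-i\delta\varphi=\delta(e^{i\varphi}-1-i\varphi)+O(\theta\delta\varphi^2),
\]
because the difference vanishes to second order at $0$ and has second derivative $O(\theta\delta)$. Insert this into Cauchy's formula. The main term gives $\delta^\delta e^{-\delta}/\delta!$, which has order $\delta^{-1/2}$. The error is at most $C\int\theta\delta\varphi^2e^{-c\delta\varphi^2}d\varphi=O(\theta\delta^{-1/2})$.
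\end{proof}

\begin{theorem}[Node polynomials for many nodes]\label{thm-main}
Let $L$ be an ample line bundle on a smooth connected complex projective variety $X$ of dimension $n\ge1$. For every integer $k\ge1$ there are constants $c,C>0$ with the following property. For all $d$ and all $1\le\delta\le cd^n$ the numbers $N_\delta$ and $U_\delta$ of $(X,L^d)$ are positive, and
\[
 \Big|\log\frac{N_\delta}{U_\delta}\Big|\le C\,\delta\,\Big(\frac\delta{d^n}\Big)^k .
\]
In particular, for all $\epsilon>0$ and $M>0$ we have $N_\delta=(1+O(d^{-M}))\,U_\delta$ as $d\to\infty$, uniformly for $\delta\le d^{n-\epsilon}$.
\end{theorem}

\begin{proof}
Take $K=2k+1$ and $t_0=\delta/U_1$. If $c$ is small then $d$ is large and $t_0$ is small, as required above. Moreover, $t_0$ has order $\delta/d^n$, and $\eta$ has order $\delta t_0^{2k}$.

By Theorem \ref{thm-conv} and Proposition \ref{prop-mayer}, Lemma \ref{lem-saddle} applies to both $F(t)$ and $\log\Xi(\nu^0_t)$ with $\theta=O(t_0)$. Let $t$ be the point where the minimum is attained for the second function, and write $\Xi=\Xi(\nu_t^0)$. Then $U_\delta$ and $\xi_\delta$ are positive, and
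\begin{equation}\label{eq-saddle}
 \Xi\le C\sqrt\delta\;\xi_\delta\,t^\delta,\qquad|\log(U_\delta/\xi_\delta)|\le C(1+\eta).
\end{equation}
By Proposition \ref{prop-lower} we also have $N_\delta\ge e^{-C\eta}\xi_\delta>0$. We distinguish two cases.

\textbf{Case 1:} $\sqrt\delta\,t_0^k\ge1$. Proposition \ref{prop-upper} gives $N_\delta t^\delta\le e^{C\eta}\,\Xi$. Together with \eqref{eq-saddle} this shows that $|\log(N_\delta/U_\delta)|\le C(\eta+\log2\delta)$. This is $O(\delta t_0^k)$, since $\delta t_0^k\ge\sqrt\delta$.

\textbf{Case 2:} $\sqrt\delta\,t_0^k<1$. Then $\eta$ is bounded. From the inequality of Proposition \ref{prop-upper} subtract the lower bounds of Proposition \ref{prop-lower} for all indices other than $\delta$. This gives
\[
 N_\delta\,t^\delta\le e^{C\eta}\,\Xi-e^{-C\eta}(\Xi-\xi_\delta t^\delta)\le(1+C\eta\sqrt\delta)\,\xi_\delta\,t^\delta .
\]
As the $\xi_j$ are non-negative, Proposition \ref{prop-mayer} shows that $|e^{F(\tau)}-\Xi(\nu_\tau^0)|\le C\eta\,\Xi$ for $|\tau|=t$. Hence $|U_\delta-\xi_\delta|\le C\eta\sqrt\delta\,\xi_\delta$ by Cauchy's inequality. Since $U_\delta/\xi_\delta$ is bounded below by \eqref{eq-saddle}, we conclude that
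\[
 |\log(N_\delta/U_\delta)|\le C\eta\sqrt\delta\le C\delta t_0^k .
\]

The last statement follows by choosing $k\ge(n+M)/\epsilon$.
\end{proof}

\begin{example}[Surfaces in $\PP^3$]
Lemma \ref{lem-saddle} applied to $F$, together with Theorem \ref{thm-main} for $k=2$, gives
\[
 N_\delta=\frac{U_1^\delta}{\delta!}\,\exp\Big(\frac{a_2\,\delta^2}{U_1^2}+O\Big(\frac{\delta}{d^n}+\frac{\delta^3}{d^{2n}}\Big)\Big)\qquad\text{for }\delta\le cd^n .
\]
For surfaces of degree $d$ in $\PP^3$ the classical formulas (see \cite{Vai03}) are
\[
 U_1=4(d-1)^3,\qquad U_2=2(d-2)(d-1)^2(4d^3-8d^2+8d-25).
\]
So $a_2=U_2-U_1^2/2=-50d^3+O(d^2)$, and we obtain
\[
 N_\delta\sim\frac{(4(d-1)^3)^\delta}{\delta!}\,\exp\Big(-\frac{25\,\delta^2}{8\,d^3}\Big)\qquad\text{for }\delta=o(d^2).
\]
In the same way, for each $\epsilon>0$ finitely many of the $a_k$ determine $N_\delta$ asymptotically for all $\delta\le d^{n-\epsilon}$.
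\end{example}

\begin{remark}
When $\delta/d^n$ is a small constant, Theorem \ref{thm-main} compares the exponential growth rates of $N_\delta$ and $U_\delta$ to all orders in this constant. It does not show that they are equal, because our constants depend on $K$. We leave this question open.
\end{remark}

\end{document}
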